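# Hamiltonian Stationary Representatives of Lagrangian Homology Classes

Claude

*Autonomous unpublished manuscript*

**Abstract:** *In any closed Kähler manifold of complex dimension $n\ge 3$, we prove that every homology class which contains a Lagrangian immersion contains infinitely many smooth connected Hamiltonian stationary Lagrangian immersions. They can be taken embedded if $n$ is odd, and for every $n\geq 3$ if the coefficients are $\mathbb Z_2$. No assumption is made on the metric and no multiple of the class is taken. In particular, every class in $H_3(X,\mathbb Z)$ of a simply connected Kähler threefold contains a smooth embedded Hamiltonian stationary Lagrangian.*

**Math. Class. 53D12, 53C42, 49Q05, 58E12**

## I Introduction

### I.1 Foreword

Let $(X,\omega,J,g)$ be a closed connected Kähler manifold of complex dimension $n$. We study the volume of immersions $\iota:M^n\to X$ under the Lagrangian constraint $\iota^*\omega=0$. Such an immersion is *Hamiltonian stationary*, or *$H$-minimal*, if it is critical for all the variations $J\nabla v$ with $v\in C^\infty(M)$. In terms of the mean curvature vector, this means
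$$\operatorname{div}(J\vec H)=0 .\tag{I.1}$$
In $\mathbb C^n$, equation (I.1) says that the Lagrangian angle is harmonic.

The notion is due to Oh [Oh1, Oh2]. As recalled by Rivière [R], the purpose of this constrained problem is to find distinguished representatives of Lagrangian homology classes. The basic question is therefore whether each such class contains a smooth solution of (I.1).

### I.2 The variational existence and regularity results

For $n=2$, Schoen and Wolfson [SW] constructed area minimizing Lagrangian surfaces. These are smooth except at isolated branch points and conical points. Singularities do occur [W], and all the stable cones minimize among discs [GLO]. Rivière [R] developed the minmax theory for Legendrian surfaces, and his regularity conjecture was proved by Pigati and Rivière [PR]. A proof of Oh's minimization conjecture in $\mathbb CP^2$ has just been proposed in [LMY].

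These results rest on conformal parametrizations, and much less is known for $n\ge3$. Orriols [Or] proved that minimizing Legendrian currents are smooth on an open dense set. Partial regularity for Lipschitz solutions of (I.1) is studied in [BOS].

### I.3 The perturbative existence results

Joyce, Lee and Schoen [JLS] found smooth solutions in every closed symplectic manifold with a compatible metric; see also [BC, Lee]. They are small Lagrangians, typically tori, inside a Darboux ball, so they are null-homologous. Other constructions, such as [LR], perturb a given solution in a special metric. To our knowledge, no earlier result gives a smooth solution in a prescribed nonzero class for an arbitrary Kähler metric.

### I.4 Main result

**Theorem I.1.** *Let $X$ be a closed connected Kähler manifold of complex dimension $n\ge3$, and let $L\to X$ be a Lagrangian immersion of a closed manifold.*

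*i) If $L$ is oriented, the class $[L]\in H_n(X,\mathbb Z)$ contains a sequence $M_k$ of smooth, closed, connected, oriented Hamiltonian stationary Lagrangian immersions. If $n$ is odd, they are embedded.*

*ii) For every $n\ge3$, and whether or not $L$ is orientable, the class $[L]\in H_n(X,\mathbb Z_2)$ contains a sequence $M_k$ of smooth, closed, connected, embedded Hamiltonian stationary Lagrangians.*

*In both cases $\operatorname{Vol}(M_k)\to\infty$, and $M_k\to X$ in Hausdorff distance.*

By the theorem of Gromov and Lees [Gr, Le], a map $f:L^n\to X$ is homotopic to a Lagrangian immersion if and only if $f^*[\omega]=0$ and $f^*TX\simeq TL\otimes\mathbb C$. Theorem I.1 therefore determines exactly which classes contain a smooth solution of (I.1), and the answer does not depend on the metric compatible with $\omega$.

**Corollary I.1.** *If $X$ is a simply connected closed Kähler threefold, every class in $H_3(X,\mathbb Z)$ contains infinitely many smooth, connected, oriented, embedded Hamiltonian stationary Lagrangians.*

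Indeed, the Hurewicz map $\pi_3(X)\to H_3(X,\mathbb Z)$ is onto, $H^2(S^3)=0$, and all complex vector bundles over $S^3$ are trivial.

The strategy is the following. We add to $L$ a network of Clifford tori of small radius $\delta$ which fills $X$, and we replace the intersection points by Hamiltonian stationary necks. A neck exerts opposite point forces on the two sheets it joins. The size of the force is free, but its sign is imposed by the angles of the sheets. The main step, Proposition IV.1, shows that these one-sided forces can cancel any small first variation, with bounds independent of $\delta$. This disposes of all the obstructions at once, including those carried by $L$, which is not assumed to be close to a solution.

Several ideas come from earlier work. The necks follow the ansatz of Lawlor [La] and Joyce, Lee and Tsui [JLT]; see [AC] for Hamiltonian stationary examples of this type. Lawlor necks are used for desingularization in [J], and the underlying surgery is Polterovich's [Po]. Balancing small rigid pieces by neck forces goes back to Kapouleas [K]; see also [BM]. Cancelling obstructions by adding many small pieces is an idea of Taubes [Ta]. The duality between one-sided forces and infinitesimal motions is that of tensegrity frameworks [RW].

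Our solutions have large volume and complicated topology. They are not minimizers.

**Open Problem 1.** *Estimate the least volume of a smooth solution of (I.1) in a given class.*

Section II contains the preliminaries and the necks. Section III builds the network and Section IV balances it. The gluing is done in Sections V and VI.

## II Notations and Preliminaries

### II.1 The first variation and its linearization

For a Lagrangian immersion $\iota$ set $E(\iota)=-\operatorname{div}(J\vec H)$, where $\vec H$ is the trace of the second fundamental form. The first variation of the volume along $J\nabla v$ is $\int vE(\iota)$.

We always use Weinstein neighbourhoods whose fibres are normal to the zero section. For a small closed 1-form $a$, let $\iota_a$ be its graph. Let $E(a)$ be $E(\iota_a)$ times the ratio of the volume densities of $\iota_a$ and $\iota$. We set $\mathcal J=DE(0)$ and write $\mathcal Jv$ for $\mathcal J\,dv$.

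On functions, $\mathcal J$ is the Hessian of the volume, so it is self-adjoint. Its principal part is $\Delta^2$. It does not depend on the Weinstein neighbourhood, since a change of neighbourhood alters the potential of a graph only at cubic order. Its coefficients are smooth functions of the jets of $\iota$ and $g$.

For $h\in C^\infty(X)$ let $S(h)=\frac12\mathcal L_{J\nabla h}\,g$. We define
$$\nu(a)(h):=\int_M E(a)\,h\circ\iota_a=\int_M\operatorname{tr}_{\iota_a}S(h)\,dvol_{\iota_a}.\tag{II.1}$$
Differentiating in the direction of a closed form $b$ gives
$$D\nu(0)[b](h)=\int_M h\,\mathcal Jb+\int_M E(\iota)\,dh(Jb^\sharp).\tag{II.2}$$

### II.2 The dilated manifold and its almost Killing potentials

From now on $g$ and $\omega$ are multiplied by $\delta^{-2}$, with $\delta\to0$. The symbols $\lesssim$, $O$ and $o$ are uniform on $X$, with constants independent of $\delta$.

Apply Moser's radial correction to the exponential map. Since $X$ is Kähler, this gives for each unitary frame a Darboux chart in which, on bounded sets and in every $C^m$ norm,
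$$g=g_0+\delta^2Q(z)+O(\delta^3),\qquad Q\text{ homogeneous quadratic}.\tag{II.3}$$
The transition maps are $O(\delta^2)$-close to affine unitary maps.

Let $\mathfrak k$ be the space of real functions on $\mathbb C^n$ spanned by the affine functions and the Hermitian quadratic forms. In a chart centred at $x$ we denote it by $\mathfrak k_x$.

Fix a maximal $\frac12$-separated set $\{x_j\}$ and let $B_j=B(x_j,1)$. We define
$$[h]=\sum_j\|S(h)\|_{C^2(B_j)},\qquad |h|_m=\sum_j\|\nabla^mh\|_{C^0(B_j)}\quad(m=1,2).$$
Using balls of another fixed radius gives equivalent quantities.

**Lemma II.1.** *On a ball of fixed radius centred at $x$, every $k\in\mathfrak k_x$ satisfies $S(k)=O(\delta^2\|dk\|_{C^0})$. Conversely, for every $h$ there is $k\in\mathfrak k_x$ with*
$$\|h-k\|_{C^4}\lesssim\|S(h)\|_{C^2}+\delta^2\|dh\|_{C^0}.\tag{II.4}$$
*Moreover, after subtracting from $h$ a global function $h_0$ with $S(h_0)=0$, we have*
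$$|h|_1\lesssim\delta^{-1}[h],\qquad |h|_2\lesssim\delta^{-1/2}[h].\tag{II.5}$$

We call $h$ *normalized* if it satisfies (II.5). Normalizing changes neither $[h]$ nor $\nu(a)(h)$.

**Proof of Lemma II.1.** In the flat metric, $S(h)$ is equivalent to the tensor $(\partial_{z_i}\partial_{z_j}h)$, whose kernel is $\mathfrak k$. Every third derivative of $h$ is a derivative of this tensor or of its conjugate. Taylor's formula and (II.3) give the first two assertions.

Let $V=J\nabla h$. In the original metric, vector fields of bounded deformation embed compactly in $L^1$ [TS], and Hamiltonian fields form a closed subspace of $L^1$. So $\|V\|_{L^1}\le C\|S(h)\|_{L^1}$ modulo Hamiltonian Killing fields. After dilation the constant becomes $C\delta^{-1}$.

The tensor $\nabla^2V$ is a linear combination of $\nabla S(h)$ and of the curvature applied to $V$. Hence $\|\nabla^2V\|_{L^1}\lesssim[h]$. By interpolation,
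$$\|\nabla V\|_{L^1}\lesssim\delta^{1/2}\|V\|_{L^1}+\delta^{-1/2}\|\nabla^2V\|_{L^1}\lesssim\delta^{-1/2}[h].$$
Finally, (II.4) and $\dim\mathfrak k<\infty$ let us replace $L^1$ norms by sums of local suprema. $\square$

The product $T^n$ of $n$ unit circles is Hamiltonian stationary in $\mathbb C^n$. By [Oh2], $\mathcal J$ multiplies the Fourier mode $m\in\mathbb Z^n$ by $|m|^4-2|m|^2+(\sum m_j)^2$. This vanishes only for $m=0$, $\pm e_j$ and $e_j-e_l$. Hence
$$\ker\mathcal J=\mathfrak k|_{T^n}.\tag{II.6}$$

### II.3 Hamiltonian stationary necks

Up to a unitary map, an ordered pair of transverse Lagrangian planes is
$$\Pi^-=\mathbb R^n,\qquad\Pi^+=\operatorname{diag}(e^{i\varphi_j})\,\mathbb R^n,\qquad\varphi\in(0,\pi)^n .$$
We call the $\varphi_j$ its angles. For $\lambda\in(0,\infty)^n$ and $\mu\in\mathbb R$ consider the polynomial
$$P(y)=y^{-2}\Big[\prod_j(1+\lambda_jy^2)-(1+\mu y^2)^2\Big].$$
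Let $\mathcal P$ be the set of $(\lambda,\mu)$ for which $P>0$ on $\mathbb R$. It is open because $n\ge3$. It is connected because it is star-shaped in $\mu$ and contains $\{\mu=0\}$. For $(\lambda,\mu)\in\mathcal P$ set
$$\psi_j(y)=\int_{-\infty}^y\frac{\lambda_j(1+\mu s^2)}{(1+\lambda_js^2)\sqrt{P(s)}}\,ds,\qquad\varphi_j=\psi_j(+\infty),\qquad I=\int_{\mathbb R}\frac{dy}{\sqrt P},$$
$$N=\{(z_1(y)x_1,\dots,z_n(y)x_n):\ y\in\mathbb R,\ x\in S^{n-1}\},\qquad z_j=\sqrt{\lambda_j^{-1}+y^2}\;e^{i\psi_j}.$$
Multiplying $(\lambda,\mu)$ by a positive number dilates $N$. The case $\mu=0$ is the Lawlor neck.

Let $G$ be the fundamental solution of $\Delta^2$ on $\mathbb R^n$. Its gradient is a negative multiple of $|x|^{2-n}x$.

**Lemma II.2.** *$N$ is a Hamiltonian stationary Lagrangian, and*
$$\textstyle\sum_j\varphi_j=\pi+2\mu I.\tag{II.7}$$
*If $\varphi\in(0,\pi)^n$, then $N$ is embedded. If $\mu\ne0$, then after a dilation its ends are the graphs over $\Pi^\pm$ of closed 1-forms*
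$$\pm\operatorname{sign}(\mu)\,dG+O(|x|^{1-n}).\tag{II.8}$$

**Proof of Lemma II.2.** We have $\bar z_jz_j'=Z:=y+i(1+\mu y^2)/\sqrt P$, which is independent of $j$. So $\partial_y$ is Hermitian orthogonal to the spheres $\{y=\text{const}\}$, and $N$ is Lagrangian. Its Lagrangian angle is $\theta=\sum\psi_j+\arg Z$.

Note that $|Z|^2P=\prod(1+\lambda_jy^2)$. Differentiating $\sin\arg Z=(1+\mu y^2)\prod(1+\lambda_jy^2)^{-1/2}$ gives
$$\theta'=2\mu/\sqrt P.$$
As $\arg Z$ goes from $\pi$ to $0$, this yields (II.7).

Put $\sigma=\sum x_j^2|z_j|^{-2}$. Then $|\partial_y|^2=|Z|^2\sigma$, and the volume density is $|Z|\sigma\prod|z_j|$. The flux density of $\theta$ is therefore $\theta'|Z|^{-1}\prod|z_j|=2\mu(\prod\lambda_j)^{-1/2}$. It is constant, so $\theta$ is harmonic.

A point of $N$ determines $|y|$. A double point thus requires $d_j(y):=\psi_j(y)-\psi_j(-y)\in\pi\mathbb Z$ for some $j$ and some $y>0$. If $\mu\ge0$, then $0<d_j<\varphi_j<\pi$. If $\mu<0$, then $d_j$ increases up to $y_0=|\mu|^{-1/2}$ and then decreases to $\varphi_j>0$. Moreover $\sum d_j(y_0)=\pi+\theta(y_0)-\theta(-y_0)<\pi$. In both cases $0<d_j<\pi$.

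As $y\to-\infty$ we have $\psi_j=\mu\,(n-2)^{-1}(\prod\lambda_l)^{-1/2}|y|^{2-n}+O(|y|^{-n})$. Together with $\psi_j(y)+\psi_j(-y)=\varphi_j$, this gives (II.8). $\square$

**Lemma II.3.** *Every $\varphi\in(0,\pi)^n$ is attained.*

**Proof of Lemma II.3.** We first show that $\varphi:\mathcal P/\mathbb R_+\to\mathbb R^n$ is proper over the open cube. Take a sequence with $1=\lambda_1\ge\dots\ge\lambda_n$ whose angles converge in $(0,\pi)^n$. Since $I$ is bounded below, $\mu$ is bounded by (II.7). We may assume that $(\lambda,\mu,P)\to(\lambda^\infty,\mu^\infty,P^\infty)$, with $P^\infty\ge0$.

Suppose that $\lambda_n\to0$. If $\mu\le0$, then $P\ge1$ wherever $1+\mu y^2\ge0$. So $\varphi_n\le\pi\sqrt{\lambda_n}\to0$, a contradiction.

If $\mu>0$, the part of $\varphi_n$ coming from $|y|\le Y$ is at most $\lambda_n(1+Y^2)\varphi_1$, which tends to $0$. There are three cases.

- If $\lambda^\infty_2=0$, then $P^\infty\ge0$ forces $\mu^\infty=0$ and $P^\infty=1$. Fatou's lemma gives $\liminf\varphi_1\ge\pi$.
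- If $\lambda_3^\infty>0$, then $P\gtrsim y^4$ for large $|y|$. The rest of $\varphi_n$ is $O(1/Y)$, so $\varphi_n\to0$.
- If $\lambda_2^\infty>0=\lambda_3^\infty$, then $\deg P^\infty\le2$. So $I\to\infty$ and $\mu\to0$. Then $P\gtrsim y^2(1+\lambda_ny^2)$ for large $|y|$. The rest of $\varphi_n$ is $O(\mu+\lambda_n|\log\lambda_n|)$, so $\varphi_n\to0$.

Each case is a contradiction, so $\lambda_n^\infty>0$. If $P^\infty$ had a real zero, then $I\to\infty$ and $\mu^\infty=0$, whereas $\mu^\infty=0$ implies $P^\infty>0$. This proves properness.

Now consider the value $(\pi/n,\dots,\pi/n)$. By (II.7), a preimage has $\mu=0$, and there $\partial_\mu\sum\varphi_j=2I\neq0$. For $\mu=0$, the difference $\varphi_j-\varphi_l$ equals $\lambda_j-\lambda_l$ times a positive integral. So the value is regular and has exactly one preimage. The degree modulo 2 is therefore 1. $\square$

Fix $\gamma=1/4$ and a Hölder exponent $\alpha\in(0,1)$. Let $C^{m,\alpha}_s(N)$ be the weighted Hölder space of functions of order $|z|^s$, and let $\chi_\pm$ be cutoffs of the two ends. We call $N$ *unobstructed* if the map
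$$\mathcal J:\ \operatorname{Span}(\chi_+G,\chi_-G)\oplus C^{4,\alpha}_{4-n-\gamma}(N)\longrightarrow C^{0,\alpha}_{-n-\gamma}(N)\tag{II.9}$$
is onto.

**Lemma II.4.** *There is an open dense set $\mathcal A\subset(0,\pi)^n$ such that each compact subset of $\mathcal A$ is realized by a compact family of unobstructed necks with $\mu\ne0$.*

**Proof of Lemma II.4.** We use the following standard facts on manifolds with Euclidean ends [LM, Ma].

- An elliptic operator asymptotic to $\Delta^2$ is Fredholm at non-integer weights.
- $\Delta:C^{m+2,\alpha}_s\to C^{m,\alpha}_{s-2}$ is onto for non-integer $s>2-n$.
- The decaying solution of $\Delta\vartheta=O(|z|^{-n-\gamma})$ equals $c_\pm|z|^{2-n}+O(|z|^{2-n-\gamma})$ on the ends.

For $\mu=0$ we have $\mathcal J=\Delta^2$. Given $f$, solve $\Delta\vartheta=f$, subtract multiples of $\Delta(\chi_\pm G)$ from $\vartheta$, and invert $\Delta$ at the weight $4-n-\gamma$. This shows that Lawlor necks are unobstructed.

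In the coordinates $(y,x)$, the metric and the second fundamental form of $N$ are algebraic in $(y,x,\lambda,\mu)$, with convergent expansions in $1/|y|$ at the ends. We may replace $G$ by $G(|y|)$ in (II.9). Then (II.9) is a real analytic family of Fredholm operators over the connected set $\mathcal P$. So it is onto outside a proper analytic subset.

Remove from $\mathcal P$ this subset, the set $\{\mu=0\}$ and the critical points of $\varphi$. Let $\mathcal A$ be the image of what remains, intersected with the cube. It is open. It has full measure by Lemma II.3 and Sard's theorem. The compactness statement follows from the inverse function theorem. $\square$

We call an unordered pair of planes *good* if its angles lie in $\mathcal A$ for both orders.

An ordered pair of oriented planes is *compatible* if $\Pi^+$ has the orientation opposite to that of $\operatorname{diag}(e^{i\varphi_j})\Pi^-$. This is the condition for the neck to carry an orientation inducing the given ones. Reversing the order replaces $\varphi_j$ by $\pi-\varphi_j$. Hence, when $n$ is odd, exactly one of the two orders is compatible.

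## III A Network of Small Tori

By a *torus* we now mean the image of the oriented torus $T^n$ under one of the charts of Section II.2. We perturb $L$ once and for all so that its only self-intersections are transverse double points with good pairs of planes.

A *flat configuration* is a locally finite family of affine unitary images of $T^n$, together with at most two affine Lagrangian planes. It is *generic* if its members meet only at transverse double points with good pairs of planes.

**Lemma III.1.** *Let $\eta>0$. For small $\delta$ there is a finite family $\mathcal T$ of tori with the following properties.*

*i) Every unitary frame is within distance $\eta$ of the frame of a member of $\mathcal T$. Each unit ball meets at most $C(\eta)$ members.*

*ii) As $\delta\to0$, every pointed limit of $M_0:=L\sqcup\bigsqcup_{T\in\mathcal T}T$ is a generic flat configuration.*

**Proof of Lemma III.1.** Take a maximal $\eta/2$-separated set of frames. Colour it with $C(\eta)$ colours, so that frames of the same colour have base points at distance at least $100\sqrt n$. We place the tori one colour at a time, moving each frame by less than $\eta/2$.

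Property ii) holds for $L$ alone. Assume it holds for the tori already placed. The limit configurations in a ball around a frame of the next colour then form a compact set of generic configurations.

For each of them, the new torus can be moved slightly so that the result is still generic. Indeed, a generic translation makes it transverse to the other members and disjoint from their double points, and a further small motion makes the new pairs good. The same choice works on a closed neighbourhood of the configuration. Finitely many such neighbourhoods cover the compact set. Placing the tori according to these finitely many choices preserves ii). $\square$

The number $\eta$ will be fixed in Section IV, and constants may depend on it. We call the double points of $M_0$ *nodes*. By compactness, ii) has the following consequences, uniformly in $\delta$.

- The angles at the nodes lie in a compact subset of $\mathcal A$.
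- There is $r_0\in(0,1)$ such that the ball of radius $10r_0$ about a node meets only the two sheets through it, and contains no other node.
- In that ball there is a *node chart*: a Darboux chart, with uniform bounds, in which the two sheets are linear planes and $g=g_0+O(|z|)$.
- Away from the nodes, distinct sheets are uniformly separated.

We now choose the set $\mathcal E$ of nodes to be opened. In case ii) of Theorem I.1 we ignore orientations and take all the nodes. In case i) we take the nodes which admit a compatible order, and we use such an order. For $n$ odd this is again every node.

Let $\mathcal U$ be the set of ordered pairs with all angles in $(\pi/3,\pi/2)$, required to be compatible in case i). If a node has an order belonging to $\mathcal U$, we use that order. It is unique. The remaining choices are arbitrary.

Lemma II.4 assigns to each $e\in\mathcal E$ a neck $N_e$, normalized by (II.8). We denote by $p_e,q_e\in M_0$ the two preimages of the node, where $p_e$ lies on the sheet whose end is $+dG$. For pairs in $\mathcal U$ we have $\mu>0$ by (II.7), so $p_e$ lies on $\Pi^+$.

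We shall use the following fact:
$$\text{any two planes are joined by a chain whose consecutive pairs lie in }\mathcal U.\tag{III.1}$$
To see this, multiply a plane by $e^{2\pi i/5}$ and reverse its orientation. This is a step in $\mathcal U$, and ten such steps return to the initial plane. Since $\mathcal U$ is open and $U(n)$-invariant, ten steps reach a neighbourhood of uniform size. The oriented Lagrangian Grassmannian is connected, and (III.1) follows.

We write $E_0,\mathcal J_0,\nu_0$ for the objects of Section II.1 attached to $M_0$.

**Lemma III.2.** *We have $E_0=O(\delta^2)$ and $|\nu_0(h)|\lesssim\delta^{3/2}[h]$. Moreover, on balls of fixed radius,*
$$\mathcal J_0k=O(\delta^2\|dk\|_{C^0})\qquad\text{for }k\in\mathfrak k_x.\tag{III.2}$$

**Proof of Lemma III.2.** The bound on $E_0$ follows from (II.3) on the tori, and from scaling on $L$. The flow of $J\nabla k$ transports $E_0$ and changes the metric at the rate $2S(k)$. This gives (III.2).

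Let $h$ be normalized. On a torus $T$, choose $k$ as in (II.4), in the chart of $T$. The quadratic part of $k$ contributes $O(\delta^2|D^2k|)$ to $\int_T\operatorname{tr}S(k)$. For the linear part, the term of order $\delta^2$ in $S(k)$ is odd in $z$ by (II.3), so it integrates to zero. Hence, with norms on a ball containing $T$,
$$\Big|\int_TE_0h\Big|\lesssim\delta^2\|S(h)\|_{C^2}+\delta^2\|\nabla^2h\|_{C^0}+\delta^3\|dh\|_{C^0}.$$

On $L$ we have $\int_LE_0=0$ and $\operatorname{Vol}(L\cap B(x,R))\lesssim R^n$. The Green function of $X$ is $O(d^{2-2n})$, and $2n-2>n$. If $\bar h$ is the mean of $h$ on $X$, the Green representation therefore gives
$$\Big|\int_LE_0h\Big|\lesssim\delta^2\int_L|h-\bar h|\lesssim\delta^2|h|_2 .$$
We conclude by summing and using (II.5). $\square$

## IV The Balancing of the Forces

We set
$$\kappa=\delta^{5/4},\qquad\text{so that}\qquad\delta^{3/2}\ll\kappa\ll\delta .$$
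On $M_0$, let $r$ be the minimum of $r_0$ and the intrinsic distance to the points $p_e,q_e$. We denote the Dirac mass at $p$ by $\boldsymbol\delta_p$.

**Proposition IV.1.** *Fix $\eta$ small enough, and let $\delta$ be small. Let $F$ be a signed measure on $M_0$ which is the sum of a function bounded by $r^{\gamma-n}$ and of masses bounded by $1$ at the points $p_e,q_e$. Assume that*
$$\Big|\int h\,dF\Big|\le[h]+\kappa|h|_1\qquad\text{for all }h\in C^\infty(X).\tag{IV.1}$$
*Then there is a distributional solution of*
$$\mathcal J_0u=F+\sum_{e\in\mathcal E}c_e(\boldsymbol\delta_{p_e}-\boldsymbol\delta_{q_e})+\kappa\zeta\tag{IV.2}$$
*with $|u|\lesssim r^{1-n}$ and $0\le c_e\lesssim1$. The function $\zeta$ is bounded in every $C^m$, vanishes on $L$, and has integral zero on each torus.*

**Proof of Proposition IV.1.** We argue by duality. For $v\in C^\infty(M_0)$ and $U\subset M_0$ set
$$\|v\|_U=\int_Ur^{\gamma-n}|v|+\sum_{p\in U\cap\{p_e,q_e\}}|v(p)|,$$
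$$D(v)=\int_{M_0}r^{1-n}|\mathcal J_0v|+\sum_e\big(v(q_e)-v(p_e)\big)_+ .$$
On each torus $T$, let $k_T$ be the orthogonal projection of $v$ onto $\mathfrak k|_{T^n}$, in the flat parametrization. Let $K(v)=\sum_T\|dk_T\|_{C^0(T)}$. We claim that there is $h\in C^\infty(X)$ with
$$\|v-h\|_{M_0}+[h]\lesssim D(v)+\delta^2K(v),\qquad|h|_1\lesssim D(v)+K(v).\tag{IV.3}$$

*Step 1: each torus.* On $T$, the operator $\mathcal J_0$ is $O(\delta^2)$-close to the flat one, and both annihilate the constants. By (II.6), the $L^1$ norm of $v-k_T$ is controlled by that of $\mathcal J_0(v-k_T)$. Local fundamental solutions of $\mathcal J_0$ are $O(d^{3-n})$. It follows that
$$\|v-k_T\|_T\lesssim\int_Tr^{1-n}|\mathcal J_0v|+\delta^2\|dk_T\|_{C^0}.\tag{IV.4}$$

*Step 2: local rigidity.* Let $R_1=10\sqrt n$ and $R_2=20\sqrt n$. Define
$$\operatorname{osc}(x,R)=\min_{k\in\mathfrak k_x}\ \max_{T\subset B(x,R)}\|k_T-k\|_{C^0(T)} .$$
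Let $K(x)$ be the maximum of $\|dk_T\|_{C^0}$ over the tori in $B(x,R_2)$. Let $m(x)$ be the maximum of $(k_{T'}(q_e)-k_T(p_e))_+$ over the nodes between two such tori, with $p_e\in T$ and $q_e\in T'$. We show that for every $\varepsilon>0$, if $\eta$ and $\delta$ are small enough, then
$$\operatorname{osc}(x,R_1)\le\varepsilon\operatorname{osc}(x,R_2)+C\big(m(x)+\delta^2K(x)\big).\tag{IV.5}$$

Otherwise there is a sequence with $\eta,\delta\to0$ along which
$$\operatorname{osc}(x,R_1)=1,\qquad\operatorname{osc}(x,R_2)\le\varepsilon^{-1},\qquad m(x)+\delta^2K(x)\to0 .$$
Subtract from all the $k_T$ a minimizer for $\operatorname{osc}(x,R_2)$, and consider the set of all subsequential limits $(T,k_T)$. This set is compact. Every oriented affine unitary image of $T^n$ in the open ball of radius $R_2$ occurs in it, and each limit $k_T$ lies in $\mathfrak k|_T$.

If two limit tori pass through a point $z$ with $(T_zT',T_zT)\in\mathcal U$, then $k_{T'}(z)\le k_T(z)$. By (III.1), used in both directions, the value $k_T(z)$ is the same for all limit pairs with $z\in T$, as long as $|z|<15\sqrt n$. Call it $H(z)$. The function $H$ is bounded and has a closed graph, so it is continuous.

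Every unit circle in an affine complex line is a coordinate circle of some torus. So $H$ satisfies $H'''+H'=0$ along all such circles. This property is invariant under translations, so it passes to the mollifications of $H$. For a smooth function it reads
$$D^3H(\xi,\xi,\xi)+3D^2H(\xi,i\xi)=0\qquad\text{for }|\xi|=1 .$$
Replacing $\xi$ by $-\xi$ shows that both terms vanish. Thus $H\in\mathfrak k$, which contradicts $\operatorname{osc}(x,R_1)=1$. This proves (IV.5).

*Step 3: patching.* Let $k_j\in\mathfrak k_{x_j}$ realize $o_j=\operatorname{osc}(x_j,R_1)$. An element of $\mathfrak k$ is controlled by its restrictions to the tori in a ball of radius $5\sqrt n$, with a constant independent of small $\eta$. The same holds for its differential. So $\|dk_j\|_{C^0}\lesssim K(x_j)+o_j$, and for $d(x_i,x_j)\le2$,
$$\|k_i-k_j\|_{C^4}\le C_0(o_i+o_j)+C\delta^2\big(K(x_i)+K(x_j)\big)\tag{IV.6}$$
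on balls of fixed radius, with $C_0$ independent of $\eta$. Chaining this inequality gives
$$\sum_j\operatorname{osc}(x_j,R_2)\le C_1\sum_jo_j+C\delta^2K(v),$$
with $C_1$ independent of $\eta$. We take $\varepsilon=1/(2C_1)$ and fix $\eta$ accordingly. Summing (IV.5) and using (IV.4) gives $\sum o_j\lesssim D(v)+\delta^2K(v)$.

Let $h=\sum\chi_jk_j$, where $(\chi_j)$ is a partition of unity subordinate to $(B_j)$ with uniform bounds. Then (IV.4), (IV.6) and Lemma II.1 give (IV.3), except for the term $\|v-h\|_L$. By (III.2) we also have
$$\int_Lr^{1-n}|\mathcal J_0(v-h)|\lesssim D(v)+\delta^2K(v).\tag{IV.7}$$

*Step 4: the immersion $L$.* Put $\tilde v=v-h$. Let $x\in L$, and let $U_R$ be the intrinsic ball of radius $R$ about $x$. For $R$ fixed and $\delta$ small, $\mathcal J_0$ is close to the flat $\Delta^2$ on $U_R$. Write $\tilde v$ as the potential of $\mathcal J_0\tilde v$ plus a solution of the homogeneous equation, and apply the interior gradient estimate to the latter. This gives a constant $c_x$ such that
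$$\|\tilde v-c_x\|_{U_1}\le CR^{-n-1}\|\tilde v\|_{L^1(U_R)}+C_R\int_{U_R}r^{1-n}|\mathcal J_0\tilde v|,$$
with $C$ independent of $R$.

Since $\eta$ is small, $U_1$ contains a point $p_e$ whose partner $q_e$ lies on a torus, and a point $q_{e'}$ whose partner $p_{e'}$ lies on a torus. As $h$ takes the same value at partners,
$$\tilde v(p_e)\ge\tilde v(q_e)-\big(v(q_e)-v(p_e)\big)_+,\qquad\tilde v(q_{e'})\le\tilde v(p_{e'})+\big(v(q_{e'})-v(p_{e'})\big)_+ .$$
These two inequalities bound $c_x$ from below and from above. Summing over a unit net of $L$ and using (IV.7), we get
$$\|\tilde v\|_L\le CR^{-1}\|\tilde v\|_L+C_R\big(D(v)+\delta^2K(v)\big).$$
Choosing $R$ large proves (IV.3).

*Step 5: duality.* By (IV.1), (IV.3) and $\delta^2\le\kappa$,
$$\int v\,dF\le\|v-h\|_{M_0}+[h]+\kappa|h|_1\lesssim D(v)+\kappa K(v).$$
The right side is a sublinear function of the triple $\big(\mathcal J_0v,\ (v(q_e)-v(p_e))_e,\ (dk_T)_T\big)$. The Hahn–Banach theorem gives $u$, $c_e$ and $\zeta$ with the stated bounds such that
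$$\int v\,dF=\int u\,\mathcal J_0v+\sum_ec_e\big(v(q_e)-v(p_e)\big)-\kappa\int\zeta v .$$
Here $c_e\ge0$ because only positive parts occur in $D(v)$. On each torus, $\zeta$ is a bounded combination of the nonconstant modes of (II.6), divided by the volume density. Since $\mathcal J_0$ is self-adjoint, this is (IV.2). $\square$

**Remark IV.1.** Apply (IV.3) to a locally constant $v$ with $v(p_e)=v(q_e)$ for all $e$. It shows that $v$ is constant. So opening the nodes of $\mathcal E$ produces a connected manifold.

From now on, a bound $O(r^s)$ includes the corresponding scale invariant bounds on derivatives and Hölder seminorms. Assume that the function part of $F$ is $O(r^{\gamma-n})$ in this sense. Let $m_p$ be the mass of the right side of (IV.2) at $p\in\{p_e,q_e\}$. In the node chart we then have
$$du=m_p\,dG+\xi_p+O(r^{3-n+\gamma}),\tag{IV.8}$$
where $\xi_p$ is a bounded constant form, and $\xi_p=0$ if $n\ge4$. Elsewhere $du=O(1)$.

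Indeed, $\mathcal J_0G-\boldsymbol\delta_p=O(r^{1-n})$. The potential of a function of order $r^{\gamma-n}$ has gradient $O(r^{3-n+\gamma})$, up to a constant when $n=3$. What remains solves the homogeneous equation and is bounded in $L^1$.

## V The Approximate Solution

Apply Proposition IV.1 to $F=\sum_e(\boldsymbol\delta_{p_e}-\boldsymbol\delta_{q_e})$, which annihilates all ambient functions. We obtain
$$\mathcal J_0u_0=\sum_ec_e^0(\boldsymbol\delta_{p_e}-\boldsymbol\delta_{q_e})+\kappa\zeta_0,\qquad1\le c^0_e\lesssim1.\tag{V.1}$$
Set
$$t=\kappa^{1/(n-2)},\qquad t_e=(\kappa c_e^0)^{1/(n-2)},\qquad\rho=t^{3/4}.$$
Note that $\kappa\le t$.

We define a Lagrangian immersion $M$ as follows. On $\{r\ge2\rho\}$ it is the graph of $\kappa\,du_0$ over $M_0$. At a node $e$, let $\ell$ be the linear function whose differential restricts to the forms $\xi_{p_e},\xi_{q_e}$ of (IV.8) on the two planes. On $\{r\le\rho\}$ we take for $M$ the neck
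$$\hat N_e=t_eN_e+\kappa\,i\nabla\ell .$$
By (II.8) and (IV.8), the neck and the graph of $\kappa\,du_0$ are graphs over the planes of closed forms which differ by
$$O\big(\kappa r^{3-n}(r^\gamma+t/r)\big)\qquad\text{for }\rho\le r\le r_0 .\tag{V.2}$$
Since $n\ge3$, this difference is exact on $\{\rho\le r\le2\rho\}$. We interpolate by cutting off a primitive.

The manifold $M$ is connected by Remark IV.1, and it is oriented in case i). It is homologous to $L$, because the tori and the surgeries lie in balls.

We transfer $r$ to $M$, letting $r\simeq t$ in the necks. At the scale $r$, the immersion has bounded geometry, so it has a Weinstein neighbourhood of width $\simeq r$ with scale invariant bounds. If $\mathcal E$ contains all the nodes, this neighbourhood is embedded, by Lemmas II.2 and III.1.

From now on $E(a)$, $\nu(a)$ and $\mathcal J$ refer to $M$. Define the weight
$$w=r^{-n}\big(r^\gamma+(t/r)^\gamma\big).$$
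It has bounded integral on unit balls, and
$$r^{\gamma-n}=o(w)\ \text{ on }\{r\le2\rho\},\qquad(t/r)\,r^{-n}=o(w)\ \text{ on }\{r\ge\rho\}.\tag{V.3}$$
We use three norms.

- For a closed 1-form, $\|a\|$ is the $C^{3,\alpha}$ norm at scale $r$ with weight $\kappa r^{3-n}$.
- For a function, $\|f\|$ is the $C^{0,\alpha}$ norm at scale $r$ with weight $\kappa w$.
- $\|\nu\|$ is the least constant such that $|\nu(h)|\le\kappa\|\nu\|\,[h]$ for all $h$.

We put $\Theta(a)=\|E(a)\|+\|\nu(a)\|$.

The pointwise estimates below all come from one observation. After rescaling a ball of radius $\simeq r$ to unit size, $E$ and $\mathcal J$ depend smoothly on the metric and on the immersion. A form with $\|a\|\le1$ has rescaled size $\kappa r^{2-n}=(t/r)^{n-2}\lesssim t/r$. In particular, for $\|a\|$ small,
$$\|DE(a)b-\mathcal Jb\|\lesssim\|a\|\,\|b\|.\tag{V.4}$$

By the last expression in (II.1), $D\nu(a)[b](h)$ is an integral of terms linear in $(b/r,\nabla b)$ and in $(S(h),\nabla S(h))$. Since $r^{1-n}$ is integrable,
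$$\|D\nu(0)[b]\|\lesssim\|b\|,\qquad\|D\nu(a)[b]-D\nu(0)[b]\|\lesssim t\,\|b\|.\tag{V.5}$$

**Lemma V.1.** *$\Theta(0)\to0$ as $\delta\to0$.*

**Proof of Lemma V.1.** In the flat metric, $E$ vanishes both for the neck and for the planes. At scale $r$, the metric is $O(r)$-close to flat, and the neck is $O(\kappa r^{2-n})$-close to the planes. Taking the mixed difference, we find $E(\hat N_e)=O(\delta^2+\kappa r^{1-n})$ in the true metric. In the core $r\simeq t$, the same bound follows from the first closeness alone.

By (V.2), the interpolation adds $O(\kappa r^{-n}(r^\gamma+t/r))$ on $\{\rho\le r\le2\rho\}$. On $\{r\ge2\rho\}$, (V.1) gives
$$E(0)=E_0+\kappa^2\zeta_0+O\big(\kappa r^{-n}\,t/r\big).$$
So $\|E(0)\|\to0$ by (V.3) and $\delta^2\ll\kappa$.

Now expand the last integral in (II.1) around $M_0$:
$$\nu(0)(h)=\nu_0(h)+\kappa\,D\nu_0[du_0](h)+o(\kappa)[h].$$
Indeed, the error per unit ball is $O(\kappa\rho^2)$ from $\{r\le2\rho\}$, and $O(\kappa t)$ from the quadratic terms elsewhere.

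The identity (II.2) extends to $u_0\in W^{2,1}$ by approximation. The Dirac masses in (V.1) cancel on $h$, and $\zeta_0$ has mean zero on each torus. Hence $|D\nu_0[du_0](h)|\lesssim\kappa|h|_1$. For normalized $h$ this is $O(\kappa\delta^{-1})[h]=o(1)[h]$. Finally $\nu_0(h)=o(\kappa)[h]$ by Lemma III.2. $\square$

## VI Proof of Theorem I.1

**Lemma VI.1.** *Let $a$ be closed, with $\|a\|$ and $\Theta=\Theta(a)$ small. There is a closed 1-form $b$ such that*
$$\|b\|\le C\Theta,\qquad\Theta(a-b)\le C\big(\|a\|+\Theta+o(1)\big)\,\Theta .$$

**Proof of Lemma VI.1.** Let $f=E(a)$.

*Step 1: the necks.* Near a node $e$, let $f_e$ be $f$ cut off at $r\simeq\sqrt t$. Then
$$f_e=O\big(\Theta\kappa\,t^\gamma r^{-n-\gamma}\big),\qquad f-\textstyle\sum_e f_e=O\big(\Theta\kappa\,r^{\gamma-n}\big).$$
Identify $M\cap\{r< r_0\}$ with a part of $\hat N_e$, using the graphs over the planes. After dilation by $t_e^{-1}$, the surjectivity of (II.9) gives a solution $v_e$ of the flat equation $\mathcal J_{\hat N_e}v_e=f_e$ with $dv_e=O(\Theta\kappa r^{3-n})$.

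On each end we cut off a primitive of $dv_e$ between $r_0/2$ and $r_0$. Summing over $e$ gives a closed form $b_1$ on $M$ with $\|b_1\|\lesssim\Theta$.

By (V.2), the operators $\mathcal J$ and $\mathcal J_{\hat N_e}$ differ by $O(r^\gamma)$ at scale $r$. Here we use that $(t/r)^2\le r^\gamma$ for $r\ge\rho$. Therefore
$$f':=f-\mathcal Jb_1=O(\Theta\kappa\,r^{\gamma-n}).\tag{VI.1}$$
Set $\nu'=\nu(a)-D\nu(0)[b_1]$. By (V.5), $\|\nu'\|\lesssim\Theta$.

*Step 2: transfer to $M_0$.* Cut $f'$ off in the cores $r\simeq t$, and push the measure $f'\,dvol$ to $M_0$ along the graphs. Call its density $f''$. By (II.1) and (II.2),
$$\nu'(h)-\int_Mf'h=\int_Mf\,(h\circ\iota_a-h\circ\iota_0)-\int_ME(0)\,dh(Jb_1^\sharp).$$
Here $|a|\lesssim t$ and $|b_1|\lesssim\Theta t$. The transfer moves points by $O(t)$, and it discards a mass $O(\Theta\kappa t^\gamma)$ at each node. With a partition of unity we can therefore write
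$$\nu'(h)-\int_{M_0}f''h=\sum_j\Lambda_j(h),\qquad|\Lambda_j(h)|\le o(\Theta\kappa)\,\|h\|_{C^1(B(x_j,2))}.$$

Choose a smooth function $f_j$ of size $o(\Theta\kappa)$, supported on the tori in $B(x_j,R_1)$, such that $\int f_jk=\Lambda_j(k)$ for all $k\in\mathfrak k_{x_j}$. This is possible because $k$ is controlled by its restrictions to these tori. Put $F=f''+\sum f_j$. Then (II.4) gives
$$\Big|\nu'(h)-\int_{M_0}Fh\Big|\le o(\Theta\kappa)\big([h]+\delta^2|h|_1\big).\tag{VI.2}$$
Hence $F/(C\Theta\kappa)$ satisfies the hypotheses of Proposition IV.1. We obtain a solution $(u,c_e,\zeta)$ of (IV.2), with all bounds multiplied by $\Theta\kappa$.

*Step 3: return to $M$.* Dilations and translations preserve (I.1) in $\mathbb C^n$, so they give closed 1-forms in the kernel of $\mathcal J_{\hat N_e}$.

A dilation by $s$ multiplies the leading term of (II.8) by $s^{n-2}$. A multiple of the dilation field is therefore a form $j_e=O(r^{3-n})$ equal to $\pm dG+O(tr^{2-n})$ on the ends, with the sign $+$ on the sheet of $p_e$. The translation fields are the forms $d\ell$ with $\ell$ linear.

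Choose $\ell_e$ to match the constants $\xi_{p_e},\xi_{q_e}$ in the expansion (IV.8) of $u$. Then
$$du-(c_ej_e+d\ell_e)=O\big(\Theta\kappa r^{3-n}(r^\gamma+t/r)\big)\qquad\text{on }\{\rho\le r\le2\rho\}.$$
Let $b_2$ be equal to $c_ej_e+d\ell_e$ for $r\le\rho$ and to $du$ for $r\ge2\rho$, interpolated by cutting off a primitive. It is closed and $\|b_2\|\lesssim\Theta$. We set $b=b_1+b_2$.

*Step 4: the new error.* We estimate $f'-\mathcal Jb_2$ in three regions.

- On $\{r\le\rho\}$ both terms are $O(\Theta\kappa r^{\gamma-n})$.
- On $\{\rho\le r\le2\rho\}$ there is an additional $O(\Theta\kappa r^{-n}\,t/r)$.
- On $\{r\ge2\rho\}$ the operators $\mathcal J$ and $\mathcal J_0$ differ by $O(t/r)$ at scale $r$, and so do the volume densities. By (IV.2), the difference is $O(\Theta\kappa r^{-n}\,t/r)-\sum f_j-\kappa\zeta$.

By (V.3), $\|f-\mathcal Jb\|=o(\Theta)$. With (V.4), this gives the required bound for $\|E(a-b)\|$.

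Now let $h$ be normalized. By (V.5),
$$\nu(a-b)(h)=\nu'(h)-D\nu(0)[b_2](h)+o(\Theta\kappa)[h].$$
As in Lemma V.1, replacing $D\nu(0)[b_2]$ by $D\nu_0[du]$ costs $O(\Theta\kappa(\rho^2+t))[h]$. By (II.2) and (IV.2),
$$D\nu_0[du](h)=\int_{M_0}Fh+O\big(\Theta\kappa\cdot\kappa|h|_1\big).$$
Since $\kappa|h|_1\lesssim\kappa\delta^{-1}[h]=o(1)[h]$, (VI.2) yields $\|\nu(a-b)\|=o(\Theta)$. $\square$

We can now conclude. Start from $a_0=0$ and let $a_{k+1}=a_k-b$, with $b$ given by Lemma VI.1. By Lemma V.1, for $\delta$ small we have inductively
$$\Theta(a_k)\le2^{-k}\Theta(0),\qquad\|a_k\|\le2C\,\Theta(0).$$
So $a_k$ converges in $C^{3,\alpha}$ to a closed form $a$ with $E(a)=0$. This is a quasilinear elliptic equation of order four for the local primitives of $a$, hence $a$ is smooth.

The graph $\iota_a$ is a closed connected Hamiltonian stationary Lagrangian, homologous to $L$. It lies in the Weinstein neighbourhood of $M$. So it is embedded whenever $\mathcal E$ contains all the nodes, that is, in case ii), and in case i) for $n$ odd.

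In the original metric, it meets every ball of radius $C\delta$, and its volume is comparable to $\delta^{-n}$. Letting $\delta\to0$ gives the sequence $M_k$. This ends the proof of Theorem I.1. $\square$
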